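# Cycles with as many chords as vertices: an inverse-Ackermann threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen, Erdős and Staton asked in 1996 how many edges force a cycle with at least as many chords as vertices, and the answer was conjectured to be linear. We disprove this. For every $\varepsilon>0$ there are graphs of arbitrarily large average degree in which every cycle $C$ has at most $\varepsilon|C|$ chords. We also show that the answer is $n\,\alpha(n)^{\Theta(1)}$, where $\alpha$ is the inverse Ackermann function.

## 1. Introduction

Let $f(n)$ be the largest number of edges in an $n$-vertex graph in which every cycle has fewer chords than vertices. The following was known.

- Chen, Erdős and Staton [2] proved that $f(n)=O(n^{3/2})$.
- Draganić, Methuku, Munhá Correia and Sudakov [5] proved that $f(n)=O(n\log^8 n)$. Letzter, Methuku and Sudakov [11] gave another proof with a larger power of the logarithm.
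- Draganić and Girão [4] proved that a large constant minimum degree forces a cycle of some length $\ell$ with $\Omega(\ell/\log^{c}\ell)$ chords.
- An upper bound of essentially $n\log\log n$ is announced in [3] as forthcoming work of Draganić and Girão.

The assertion $f(n)=O(n)$ is known as the Chen–Erdős–Staton conjecture; see [3, 4]. As noted in [4], it was open even with $\varepsilon|C|$ chords in place of $|C|$.

For positive integers $t$, put $A_1(t)=2t$ and $A_{j+1}(t)=A_j^{(t)}(1)$, where the superscript denotes iteration. Thus $A_2(t)=2^t$, and $A_j(t)$ is monotone in both variables. Let $\alpha(n)=\min\{j:A_j(j)\ge n\}$.

**Theorem 1.** There are constants $c,C>0$ such that, for all large $n$,
$$c\,\frac{n\,\alpha(n)}{\log\alpha(n)}\le f(n)\le C\,n\,\alpha(n)^{202}.$$

In particular, the conjecture is false. We have not optimised the exponent $202$, and we do not determine the correct power of $\alpha(n)$. Theorem 1 follows from two stronger statements.

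**Theorem 2.** For all integers $r,p\ge1$ there is a bipartite graph $G$ of average degree at least $r$ in which every cycle $C$ has at most $2|C|/p$ chords. Moreover, $\alpha(|G|)=O(r\log(2pr))$.

**Theorem 3.** Let $k\ge22$ be an integer. Every $n$-vertex graph of average degree at least $(2^{110}k\,\alpha(n))^{202}$ has a cycle $C$ whose vertex set spans at least $k|C|/10$ edges.

*Proof of Theorem 1.* For the upper bound take $k=22$. For the lower bound take $p=3$ and $r=\lfloor c'\alpha(n)/\log\alpha(n)\rfloor$, with $c'>0$ small. The graph $G$ of Theorem 2 then satisfies $\alpha(|G|)<\alpha(n)$, so $|G|<n$. Take $\lfloor n/|G|\rfloor$ disjoint copies of $G$ and add isolated vertices. The resulting graph has at least $rn/4$ edges. ∎

### Methods

In the language of Kim, Liu, Sharifzadeh and Staden [9], the problem asks for a dense *Hamiltonian subset*. Parts of our arguments resemble two devices by which they control cycles in the sparse case of their proof of Komlós's conjecture.

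In [9, §5.4], a bound on the maximum degree supplies vertices that are pairwise far apart. In our construction, far-apart vertices limit chords. New structure is attached only at far-apart vertices, so a path wastes many vertices between two visits to it. We combine this with layers of random stars of rapidly growing sizes, an idea of Pyber, Rödl and Szemerédi [12]. The resulting Ackermann-type recursion is reminiscent of [1].

In [9, §§5.2–5.3], gadgets called webs, with disjoint interiors and overlapping exteriors, are joined cyclically, and a small fraction of them is given up. Our gadgets are cycles, and their exteriors lie in a small shared set. Joining them produces longer cycles, so the step can be iterated. The losses in density are summable, as in the work of Komlós and Szemerédi [10]. In place of expansion we use a new selection lemma (Lemma 7), which is where $\alpha(n)$ enters the upper bound.

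We use three classical facts.

- **Hajnal–Szemerédi [7].** A graph of maximum degree less than $m$, whose order is a multiple of $m$, can be partitioned into $m$ independent sets of equal size.
- **Erdős–Gallai [6].** For an integer $R\ge2$, a $v$-vertex graph with no cycle of length at least $2R$ has at most $Rv$ edges.
- **Binomial medians [8].** A binomial random variable with integer mean $\mu$ is at least $\mu$ with probability at least $1/2$.

For a graph, path or cycle $F$, we write $|F|$ for its number of vertices.

## 2. The construction: proof of Theorem 2

Put $b=r(r+1)$, and let $g=2^h$ be the least power of two exceeding $pb$. Put $x_0=16g^2$. Then
$$2^x\ge x^{4g}\qquad\text{for all }x\ge x_0. \tag{1}$$
A set is *$s$-separated* in a graph if any two of its vertices are at distance at least $s$.

### 2.1 The procedure

We start with a set $L$ of $n$ isolated vertices, called *points*, and a global counter $x=x_0$. The value of $n$ is fixed below. There are two operations on a set $U\subseteq L$.

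- **Layer$(U)$.** Replace $x$ by $2^x$. Partition $U$ uniformly at random into classes of size $x$. For each class add a new vertex, called a *hub*, adjacent to exactly that class.
- **Split$(U)$.** Replace $x$ by $2^x$. By some fixed rule, partition $U$ into sets of size $n/x$, each $g$-separated in the current graph.

They are used by two recursive procedures.

- **Build$(j,U)$.** If $j=0$, do nothing. Otherwise perform Layer$(U)$ and then call Spread$(j-1,U,1)$.
- **Spread$(j,U,s)$.** If $s=g$, call Build$(j,U)$. Otherwise perform Split$(U)$, and call Spread$(j,U',2s)$ for each resulting set $U'$ in turn.

Let $G$ be the graph produced by Build$(r,L)$. By induction, Build$(j,U)$ and Spread$(j,U,s)$ create only hubs whose neighbours lie in $U$, and give each point of $U$ exactly $j$ new neighbours.

We check that the procedure is well defined. Every set used has size $n/x'$, where $x'$ is $1$ or a value already taken by the counter. Splitting such a set produces $x/x'$ sets, where $x$ is the new value. Hence the finite tree of calls and the sequence of counter values depend only on $r$ and $p$. Let $x^*$ be the final counter value, and set $n=2^{x^*}$. All divisibility conditions hold, since all the numbers are powers of two and $n\ge(x^*)^2$.

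Just before a split, with counter value $x$, the graph has maximum degree at most $x$. Each point therefore has fewer than $x^g$ other points at distance less than $g$. The required number of sets is at least $2^x/x\ge x^g$. So the split exists by the Hajnal–Szemerédi theorem.

Number the layers $1,\dots,M$ in order of creation. Let layer $i$ be built on $U_i$, with hub set $T_i$ and hub degree $d_i$. Then
$$d_1\ge2^{x_0},\qquad d_{i+1}\ge2^{d_i},\qquad |U_i|\ge n/d_i,\qquad |T_i|\le n/d_i. \tag{2}$$
Thus $G$ has $rn$ edges and at most $2n$ vertices, so its average degree is at least $r$.

### 2.2 Paths have few neighbours in later layers

**Lemma 4.** Whenever Spread$(j,U,s)$ is called, $U$ is $s$-separated in the current graph.

*Proof.* This is trivial for $s=1$. Suppose it holds for a call with $s<g$, made when the graph is $F$. Consider the moment when its subcall Spread$(j,U',2s)$ begins. Every hub added since $F$ has all its neighbours in $U\setminus U'$.

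Take a path between two points of $U'$. If it lies in $F$, it has length at least $g\ge2s$. Otherwise it begins and ends with two edge-disjoint paths of $F$, each joining $U'$ to $U\setminus U'$. Each of these has length at least $s$. ∎

**Lemma 5.** Suppose layer $i$ is created during a call Build$(j,U)$. Let $F$ be the graph induced by $U$ and the hubs that this call creates in layers up to and including $i$. For $a\in U$, let $w(a)$ be the number of neighbours of $a$ that this call creates in layers $i$ and later. Give hubs weight $0$. Then every path $P$ in $F$ has total weight
$$w(P)\le |P|/p+j(j+1).$$

*Proof.* We use induction on $j$. If layer $i$ is the first layer of the call, then $F$ is a star forest and $w(P)\le2j$. This includes the case $j=1$.

After its first layer, the call runs Build$(j-1,W_1),\dots,$ Build$(j-1,W_m)$ in order, where $W_1,\dots,W_m$ partition $U$. Suppose layer $i$ belongs to the subcall on $W_l$, and let $F'\subseteq F$ be the corresponding graph for that subcall. On $W_l$, the weights for the call and the subcall agree.

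Points in earlier sets have weight $0$. Points in later sets have weight $j-1$ and degree $1$ in $F$, so they can only be ends of $P$. Thus the vertices outside $F'$ contribute at most $2(j-1)$, and we may assume that $P$ meets $F'$.

Let $P_1,\dots,P_t$ be the maximal subpaths of $P$ in $F'$. The segment of $P$ between two consecutive ones joins two points of $W_l$, and it existed before the subcall began. By Lemma 4, it has at least $g-1\ge pb$ internal vertices. Hence $\sum_u|P_u|\le|P|-(t-1)pb$. By induction,
$$w(P)\le \frac{|P|}{p}-(t-1)b+t\,j(j-1)+2(j-1)\le\frac{|P|}{p}+j(j+1),$$
since $j(j-1)\le b$. ∎

### 2.3 Small sets are sparse in earlier layers

Write $\deg_X(y)$ for the number of neighbours of $y$ in $X$.

**Lemma 6.** With positive probability, for every $i$ and every $X\subseteq L$ with $|X|\le n/d_i^{8p}$,
$$\sum_{y\in T_1\cup\dots\cup T_i}\max\{\deg_X(y)-1,0\}\le(1+1/p)|X|. \tag{3}$$

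*Proof.* Fix $i$ and $1\le s\le n/d^{8p}$, where $d=d_i$. Put $m=\lfloor(1+1/p)s\rfloor+1$.

A *pattern* on an $s$-set $X$ is a set of $m$ labelled pairs from $X$, with labels in $\{1,\dots,i\}$, such that the pairs with any given label form a forest. A pair may appear with several labels. The pattern *occurs* if every pair with label $j$ has a common neighbour in $T_j$. If $X$ violates (3), then some pattern on $X$ occurs.

Condition on everything before layer $j$; this determines $U_j$. The forest with label $j$ can occur only if its non-isolated vertices lie in $U_j$. Root its components and reveal the classes of their vertices, parents before children. Each child falls in its parent's class with conditional probability at most $d_j/(|U_j|-s)\le2d^2/n$. So a given pattern occurs with probability at most $(2d^2/n)^m$.

Since $i\le d$ and $m\ge s$, there are at most $(eds/2)^m$ patterns on $X$. The probability that some $s$-set violates (3) is therefore at most
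$$\Big(\frac{en}{s}\Big)^s\Big(\frac{ed^3s}{n}\Big)^m\le\Big(e^3d^6(s/n)^{1/p}\Big)^s\le(e^3/d^2)^s.$$
By (2), the sum over all $i$ and $s$ is less than $1$. ∎

Fix an outcome satisfying Lemma 6.

### 2.4 Counting chords

Let $C$ be a cycle with point set $X$ and hub set $Y$, and put $s=|X|=|Y|$. The number of chords of $C$ is
$$\sum_{y\in Y}(\deg_X(y)-1)-s.$$
Put $d_0=1$, and let $i\in\{0,\dots,M\}$ be largest with $s\le n/d_i^{8p}$. Let $w(a)$ be the number of neighbours of the point $a$ in layers $i+1$ and later. By (3), $C$ has at most $s/p+w(X)$ chords. If $i=M$, we are done.

Otherwise put $d=d_{i+1}$, so that $n<sd^{8p}$. Delete from $C$ its hubs in layers $i+2$ and later, or delete one edge if it has no such hub. By (1) and (2), the number of resulting paths is at most
$$1+\frac{2n}{2^d}\le\frac{3n}{2^d}\le\frac{3s\,d^{8p}}{d^{4g}}\le\frac{3s}{d}\le\frac{s}{pb}.$$
Apply Lemma 5 to each of these paths, with the call Build$(r,L)$ and layer $i+1$. This gives $w(X)\le2s/p+s/p$. Hence $C$ has at most $4s/p=2|C|/p$ chords.

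### 2.5 The order of the graph

Give a call without subcalls height $1$. Then Build$(r,L)$ has height $D=r(h+2)+1$ in the tree of calls.

We claim that a call of height at most $j$, started with counter $x$, ends with counter at most $A_{2j}(x)$. This is clear for $j=1$. A call of height $j+1$ raises the counter to at most $y=2^x$ and then makes at most $y$ subcalls. It therefore ends with counter at most
$$A_{2j}^{(y)}(y)\le A_{2j+1}(2y)\le A_{2j+1}\big(A_{2j+2}(x-1)\big)=A_{2j+2}(x).$$
Here we used $2^{x+1}\le A_3(x-1)$ for $x\ge5$. This proves the claim.

Since $x_0=2^{2h+4}\le A_{2D+1}(2h+4)$, we get $x^*\le A_{2D+1}(2h+5)$. Hence
$$|G|\le2^{x^*+1}\le A_{2D+1}(2h+7)\le A_{2D+1}(2D+1).$$
So $\alpha(|G|)\le2D+1=O(r\log(2pr))$, which proves Theorem 2. ∎

## 3. A selection lemma

The rest of the paper proves Theorem 3 and does not use the notation of Section 2.

**Lemma 7.** Let $\kappa,\beta\ge1$, and let $K$ be a positive integer. Let $J$ be a bipartite graph with classes $Q$ and $S$, where $1\le|Q|\le A_K(K)$ and $|S|\le\beta|Q|$. Suppose that certain cycles of $J$ are called *necklaces*, and that for all $Y\subseteq Q$ and $T\subseteq S$,
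$$J[Y\cup T]\text{ contains no necklace}\ \Longrightarrow\ e(Y,T)\le\kappa(|Y|+|T|). \tag{4}$$
Then there is a nonempty $X\subseteq Q$ with $|N_J(X)|\le40\kappa\beta K^2|X|$ such that either $|X|=1$, or $X$ is the set of vertices of $Q$ covered by a family of vertex-disjoint necklaces.

*Proof.* Put $\Lambda=40\kappa\beta K^2$, and suppose there is no such $X$.

For $j=1,2,\dots$, choose a family of vertex-disjoint necklaces that avoids $X_1\cup\dots\cup X_{j-1}$ and covers as many vertices as possible. Let it cover $X_j\subseteq Q$ and $S_j\subseteq S$, and put $x_j=|X_j|=|S_j|$. Stop when no necklace is available, say after $m$ steps. The sets $S_j$ may overlap. We have $x_1\ge\dots\ge x_m$, and $|N_J(X_j)|>\Lambda x_j$ for all $j$.

Put $y=\sum_jx_j$. If $y<|Q|/2$, apply (4) to $S$ and the uncovered part of $Q$. This gives a vertex of $Q$ of degree at most $\kappa(1+2\beta)\le\Lambda$, a contradiction. Hence $|S|\le2\beta y$.

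For an interval $I=[a,b]\subseteq[2,m]$, put
$$X_I=\bigcup_{j\in I}X_j,\qquad x_I=|X_I|,\qquad c(I)=\frac{e(X_I,S\setminus S_{a-1})}{x_I}.$$
By the maximality of the $(a-1)$th family, no necklace lies within $X_I\cup(S\setminus S_{a-1})$. Therefore
$$e(X_I,T)\le\kappa(x_I+|T|)\qquad\text{for all }T\subseteq S\setminus S_{a-1}. \tag{5}$$

Define $\lambda_K=5\kappa\beta$ and $\lambda_{i-1}=(1+1/K)\lambda_i+2\kappa$ for $i=K,\dots,1$. Then $\lambda_0\le3(\lambda_K+2\kappa K)\le21\kappa\beta K$. Put $B=6(K+1)$, so that $B\le\Lambda-\lambda_0$.

**Claim A.** If $c(I)\le\lambda_0$, then $x_{a-1}\ge Bx_b$.

Indeed, some $j\in I$ has $e(X_j,S\setminus S_{a-1})\le\lambda_0x_j$. Thus $\Lambda x_j<|N_J(X_j)|\le x_{a-1}+\lambda_0x_j$. The claim follows because $x_j\ge x_b$.

**Claim B.** Let $1\le i\le K$ and $t\ge1$ be integers. If $c(I)\le\lambda_i$ and $x_I\ge Bt\,x_{a-1}$, then $x_{a-1}\ge B\,A_i(t)\,x_b$.

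We use induction on $i$. Put $u=x_{a-1}$. Every $j\in I$ has $x_j\le u$, so we can partition $I$ into intervals $I'$ with $u\le x_{I'}<3u$. Call such an interval *good* if
$$e(X_{I'},S\setminus S_{a-1})\le(1+1/K)\lambda_i\,x_{I'}.$$
By Markov's inequality, the sum of $x_{I'}$ over the good intervals is at least $x_I/(K+1)$. So there are at least $x_I/(3u(K+1))\ge t+1$ good intervals.

For a good $I'=[a',b']$, apply (5) to $I'$ with $T=S_{a-1}\setminus S_{a'-1}$. Since $|T|\le u\le x_{I'}$, we get
$$c(I')\le(1+1/K)\lambda_i+2\kappa=\lambda_{i-1}.$$

Let $I_s=[a_s,b_s]$, for $0\le s\le t$, be good intervals in increasing order. Put $r_s=u/x_{b_s}$. Claim A gives $r_0\ge B$. For $s\ge1$ we have $x_{a_s-1}\le x_{b_{s-1}}$, and therefore
$$x_{I_s}\ge r_{s-1}\,x_{a_s-1},\qquad r_s\ge r_{s-1}\,\frac{x_{a_s-1}}{x_{b_s}}.$$

If $i=1$, Claim A now gives $r_t\ge B^{t+1}\ge B\,A_1(t)$. If $i\ge2$, the induction hypothesis applied to $I_s$ shows that $r_{s-1}\ge Bz$ implies $r_s\ge B\,A_{i-1}(z)$, for every positive integer $z$. Hence $r_t\ge B\,A_{i-1}^{(t)}(1)=B\,A_i(t)$. Since $u/x_b\ge r_t$, Claim B follows.

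Finally, $x_1<|S|/\Lambda\le y/(20K^2)$. So $I=[2,m]$ satisfies $x_I\ge19K^2x_1\ge BKx_1$ and $x_I\ge y/2$. By (5), $c(I)\le\kappa(1+4\beta)\le\lambda_K$. Claim B gives $x_1\ge B\,A_K(K)>|Q|$, a contradiction. ∎

## 4. Merging cycles

In Sections 4 and 5, $H$ is a simple graph with a fixed orientation in which all out-degrees are at most $k$. Cycles need not respect the orientation. For $V\subseteq V(H)$, write $e(V)=e(H[V])$, and note that $e(V)\le k|V|$.

A *cover* of $V$ is a partition of $V$ into *parts*, each of which is a single vertex or a specified cycle of $H$.

Suppose a cycle has nonnegative vertex weights with sum $\omega$, and let $t>0$. Walk around the cycle, ending the current path as soon as its weight exceeds $t$. This partitions its vertices into at most $1+\omega/t$ paths, called *$t$-windows*. The internal vertices of each window have total weight at most $t$. All windows except possibly one have weight more than $t$.

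**Lemma 8.** Let $V$ have $v$ vertices and a cover with $N$ parts, of which $N_1$ are cycles. Let $t>0$, and let $h$ be a positive integer. Then some $V'\subseteq V$ has a cover, with each part labelled *light* or *heavy*, such that the following hold.

(a) $e(V')\ge e(V)-2ktN$.

(b) There are at most $3v/(ht)$ heavy parts and at most $N_1$ light cycles. Each light cycle has fewer than $ht$ vertices. Each singleton is light and was a singleton of the original cover.

(c) Let $M$ be a set of edges, each joining two different parts, of which at least one is light and at least one is a cycle. If no vertex of a cycle lies in two edges of $M$, then $|M|\le36h^2(N+6v/t)$.

*Proof.* Give each vertex $u$ weight $1+\deg_{H[V]}(u)/k$. The total weight is at most $3v$. Whenever we delete a vertex, we move its weight to a surviving vertex. A part is *heavy* if it is a cycle of weight at least $ht$, and *light* otherwise.

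We show that, if (c) fails, we can reduce the number of light parts, losing at most $2kt$ edges for each unit of reduction. The operation creates no singletons and does not increase the number of light cycles. Repeating it proves the lemma.

Let $M$ violate (c). Cut every cycle into $t$-windows, and regard each singleton as a window. There are at most $N+3v/(ht)$ parts, and hence at most $N+6v/t$ windows.

Independently for each part, choose some of its windows at random. If the part has $w<2(h+2)$ windows, choose one uniformly. Otherwise choose a uniformly random rotation of a fixed set of $\lfloor w/(h+2)\rfloor$ windows at pairwise cyclic distance at least $h+2$. Then:

- each window is chosen with probability at least $1/(6h)$;
- each light part has exactly one chosen window;
- each arc between two chosen windows of the same cycle has weight at least $ht$.

For some outcome, more than $N+6v/t$ edges of $M$ join chosen windows. So the loopless multigraph that these edges form on the chosen windows contains a cycle $\Gamma$, of some length $j\ge2$.

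In each window of $\Gamma$ that belongs to a cycle of the cover, the two edges of $\Gamma$ arrive at distinct vertices $u,u'$. Remove the segment of the window between $u$ and $u'$: delete its internal vertices and move their weight to $u$. Then add the edges of $\Gamma$. This replaces the parts met by $\Gamma$ with a $2$-regular graph, whose cycles become parts of the new cover. The deleted vertices have weight at most $jt$, so the number of induced edges drops by at most $jkt$.

If all parts met by $\Gamma$ are light, each of them contains exactly one window of $\Gamma$. They merge into one cycle, so the number of light parts falls by at least $j-1\ge j/2$. At least one of these parts was a cycle, so the number of light cycles does not increase.

Suppose instead that $\Gamma$ meets a heavy part. We claim that every new cycle is heavy. This is clear for a new cycle containing an arc between two different windows of $\Gamma$ on the same old cycle. Any other new cycle passes only through parts containing exactly one window of $\Gamma$. It therefore follows all of $\Gamma$ and receives all the weight of the parts involved, which proves the claim. Every edge of $\Gamma$ meets a light part, so at least $j/2$ light parts disappear. ∎

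Next we eliminate singletons.

**Lemma 9.** Let $q\ge2^{110}$ be an integer, and put $\ell=q^{100}$. Suppose $W$ has a cover with at most $q^{21}|W|/\ell$ parts, of which $N_1$ are cycles. Then some $V\subseteq W$ satisfies $e(V)\ge e(W)-3k|W|/q$ and can be partitioned into at most $N_1+3|W|/(q^3\ell)$ cycles.

*Proof.* Apply Lemma 8 with $t=\ell/q^{22}$ and $h=q^{25}$. This loses at most $2k|W|/q$ edges and gives the stated bound on the number of cycles.

For each cycle vertex adjacent to a singleton, choose one edge to a singleton. By (c), there are at most $252|W|/q^{28}$ such vertices. Every edge at a singleton has as its tail either one of these vertices or a singleton. So deleting all singletons loses at most $k|W|(252q^{-28}+q^{-79})\le k|W|/q$ further edges. ∎

## 5. The iteration

A *$(\rho,q)$-system* is a nonempty set $V\subseteq V(H)$ with $e(V)\ge\rho k|V|$, partitioned into at most $|V|/q^{100}$ cycles. Necessarily $\rho\le1$.

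**Lemma 10.** Let $q\ge\max\{2^{110},k,\alpha(|H|)\}$ be an integer, and let $\rho\ge1/10$. If $H$ has a $(\rho,q)$-system, then it has either a $(\rho-13/q,\,2q)$-system or a cycle $C$ with $e(V(C))\ge(\rho-13/q)k|C|$.

*Proof.* Put $\ell=q^{100}$. We shall find a nonempty set $W$ with a cover, $N_1$ of whose parts are cycles, such that:

(i) $e(W)\ge(\rho-10/q)k|W|$;

(ii) the cover has at most $q^{21}|W|/\ell$ parts;

(iii) either $N_1\le20|W|/(q\ell)$, or $N_1=1$ and $|W|\le2q^2\ell$.

This suffices. Indeed, Lemma 9 then gives $V^*\subseteq W$ with $e(V^*)\ge(\rho-13/q)k|W|$. In particular $|V^*|\ge|W|/20$. In the first case of (iii), $V^*$ is partitioned into at most
$$\frac{21|W|}{q\ell}\le\frac{420|V^*|}{q\ell}\le\frac{|V^*|}{(2q)^{100}}$$
cycles. In the second case it is partitioned into at most $1+6/q$ cycles, so it is a single cycle.

**Preparation.** Let $V$ be the given system, and put $v=|V|$. Apply Lemma 8 with $t=\ell/q$ and $h=q^3$. We obtain a set $V'$ with $e(V')\ge(\rho-2/q)kv$. It is partitioned into at most $3v/(q^2\ell)$ heavy cycles and at most $v/\ell$ light cycles. Each light cycle has fewer than $q^2\ell$ vertices.

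Let $Z$ be the union of the heavy cycles. Call $Z$ and each of the light cycles a *unit*. Let $S$ be the vertex set of a maximal matching of edges between different units. Every edge between different units meets $S$, and (c) gives
$$|S|\le504q^7v/\ell\le q^8v/\ell.$$

A unit *owns* an edge of $H[V']$ if the tail of the edge lies in that unit and outside $S$. The head of such an edge lies in the same unit or in $S$. At least $(\rho-3/q)kv$ edges are owned.

Call a unit $U$ *rich* if it owns at least $(\rho-6/q)k|U|$ edges. No unit $U$ owns more than $k|U|$ edges, so the rich units cover at least $3v/q$ vertices. Light cycles with fewer than $\ell/q$ vertices cover at most $v/q$ vertices. So one of the following two cases holds.

**Case 1: $Z$ is rich and $|Z|\ge v/q$.** Take $W=Z\cup S$, covered by the heavy cycles and singletons. Then
$$e(W)\ge(\rho-6/q)k|Z|,\qquad |S|\le q^9|Z|/\ell\le|Z|/q,\qquad N_1\le3|Z|/(q\ell).$$
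Hence (i)–(iii) hold.

**Case 2: the rich light cycles with at least $\ell/q$ vertices cover at least $v/q$ vertices.** There are at least $v/(q^3\ell)$ such cycles. Select each independently with probability $1/q$. Given that $C$ is selected, with probability at least $1/2$ it owns at most $2k|C|/q$ edges with head in another selected cycle. Let $Q$ be the family of selected cycles with this property, and fix an outcome with $|Q|\ge v/(2q^4\ell)$.

Let $S'$ consist of the vertices of $S$ that lie on no cycle of $Q$. Then $|S'|\le2q^{12}|Q|$. For $C\in Q$, let $E_C$ be the set of edges owned by $C$ with head in $V(C)\cup S'$. We have
$$|E_C|\ge(\rho-8/q)k|C|.$$
Weight each vertex of $C$ by the number of edges of $E_C$ containing it. The total weight is at most $2k|C|$. Cut $C$ into $(k|C|/q)$-windows; there are at most $3q$ of them.

Let $J$ be the bipartite graph with classes $Q$ and $S'$ in which $C$ is joined to $s$ if some edge of $E_C$ has head $s$. Call a cycle $C_1s_1C_2s_2\dots C_ms_m$ of $J$ a *necklace* if $m\ge q^2$ and, for each $i$, some window of $C_i$ contains distinct vertices $u_i,u_i'$ with $s_{i-1}u_i,\ u_i's_i\in E(H)$. Indices are taken modulo $m$.

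We verify (4) with $\kappa=3q^4$. Suppose $J[Y\cup T]$ has no necklace. Let $C\in Y$ have $d$ neighbours in $T$, and choose one edge of $E_C$ to each of them. At least $d/(3q)$ of these edges have their tails in one window. Since $k\le q$, we can take at least $d/(3q^2)$ of those with distinct tails. Keep the corresponding edges of $J$, and do this for every $C\in Y$.

Any cycle of length at least $2q^2$ formed by kept edges would be a necklace. By the Erdős–Gallai theorem, at most $q^2(|Y|+|T|)$ edges are kept. This proves (4).

Apply Lemma 7 with $\beta=2q^{12}$ and $K=q$. We obtain a nonempty $X\subseteq Q$ with $|N_J(X)|\le q^{19}|X|$. Put $z=\sum_{C\in X}|C|$. Then
$$|X|\le qz/\ell,\qquad |N_J(X)|\le q^{20}z/\ell\le z/q.$$

If $|X|=1$, keep its one cycle unchanged. Otherwise $X$ is the set covered in $Q$ by a family of disjoint necklaces. Turn each necklace into a single cycle of $H$ as follows. For each $i$, remove the segment of the window between $u_i$ and $u_i'$, deleting its internal vertices, and add the edges $s_{i-1}u_i$ and $u_i's_i$. The deleted vertices meet at most $k|C|/q$ edges of each $E_C$.

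Let $W$ consist of $N_J(X)$ and the surviving vertices of the cycles in $X$. Cover $W$ by the resulting cycles and singletons. Then $e(W)\ge(\rho-9/q)kz$, and so
$$z/20\le|W|\le(1+1/q)z.$$
This gives (i). The cover has at most $|X|+|N_J(X)|\le2q^{20}z/\ell$ parts, which gives (ii). If $|X|=1$, then $N_1=1$ and $|W|\le2q^2\ell$. Otherwise $N_1\le|X|/q^2\le20|W|/(q\ell)$. So (iii) holds. ∎

## 6. Proof of Theorem 3

Let $G$ satisfy the hypothesis of the theorem. Put
$$K=\alpha(n),\qquad q=2^{110}kK,\qquad \ell=q^{100},\qquad \Lambda=400\ell K^2,\qquad d=4k\ell\Lambda.$$
The average degree of $G$ is at least $q^{202}\ge4d$. So $G$ has a bipartite subgraph of minimum degree at least $d$. Let its classes be $Q$ and $S$, with $|Q|\ge|S|$. Keep exactly $d$ edges at each vertex of $Q$, and call the resulting graph $J$.

Call every cycle of $J$ of length at least $20\ell$ a necklace. By the Erdős–Gallai theorem, Lemma 7 applies with $\kappa=10\ell$ and $\beta=1$. It gives a nonempty $X\subseteq Q$ with $|N_J(X)|\le\Lambda|X|$. Since $d>\Lambda$, we have $|X|>1$. Thus $X$ is the set covered in $Q$ by at most $|X|/(10\ell)$ disjoint necklaces.

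Mark each vertex of $N_J(X)$ independently with probability $(k-2)/d$. Each vertex of $X$ has at least $k-2$ marked neighbours with probability at least $1/2$. Hence, with probability at least $1/3$, at least a quarter of the vertices of $X$ do. By Markov's inequality, with probability at least $3/4$ there are at most $|X|/\ell$ marked vertices. Fix an outcome with both properties.

Let $H$ consist of the necklaces together with $k-2$ edges to marked vertices from each vertex of $X$ that has that many. Orient all edges away from $X$, so that out-degrees are at most $k$. For $W=V(H)$ we have $2|X|\le|W|\le2.01|X|$. As $k\ge22$,
$$e(W)\ge(k-2)|X|/4\ge k|W|/9.$$

The necklaces and the remaining singletons form a cover of $W$. It has at most $|W|/\ell$ parts, of which at most $|W|/(20\ell)$ are cycles. Lemma 9 gives $V\subseteq W$ with $e(V)\ge(1/9-3/q)k|W|$, partitioned into at most $|W|/(10\ell)$ cycles. Since $|V|\ge e(V)/k\ge|W|/10$, this is a $(1/9-3/q,\,q)$-system in $H$.

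Now apply Lemma 10 repeatedly, with parameters $q,2q,4q,\dots$. The density parameter always remains at least
$$\frac19-\frac3q-\sum_{i\ge0}\frac{13}{2^iq}=\frac19-\frac{29}{q}\ge\frac1{10}.$$
A system with parameter $2^iq$ has at least $(2^iq)^{100}$ vertices, so the process must stop. It stops with a cycle $C$ whose vertex set spans at least $k|C|/10$ edges of $H\subseteq G$. ∎

## References

1. N. Alon, A. Kostochka, B. Reiniger, D. B. West and X. Zhu, Coloring, sparseness and girth, *Israel J. Math.* 214 (2016), 315–331.
2. G. Chen, P. Erdős and W. Staton, Proof of a conjecture of Bollobás on nested cycles, *J. Combin. Theory Ser. B* 66 (1996), 38–43.
3. N. Draganić, New tools for sparse graph embeddings: Hybrid expanders and application to nested cycles, arXiv:2610.16572.
4. N. Draganić and A. Girão, Cycles with almost linearly many chords, arXiv:2601.08769.
5. N. Draganić, A. Methuku, D. Munhá Correia and B. Sudakov, Cycles with many chords, *Random Structures Algorithms* 65 (2024); arXiv:2306.09157.
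6. P. Erdős and T. Gallai, On maximal paths and circuits of graphs, *Acta Math. Acad. Sci. Hungar.* 10 (1959), 337–356.
7. A. Hajnal and E. Szemerédi, Proof of a conjecture of P. Erdős, in *Combinatorial Theory and its Applications II*, North-Holland, 1970, 601–623.
8. R. Kaas and J. M. Buhrman, Mean, median and mode in binomial distributions, *Statist. Neerlandica* 34 (1980), 13–18.
9. J. Kim, H. Liu, M. Sharifzadeh and K. Staden, Proof of Komlós's conjecture on Hamiltonian subsets, *Proc. London Math. Soc.* 115 (2017), 974–1013.
10. J. Komlós and E. Szemerédi, Topological cliques in graphs II, *Combin. Probab. Comput.* 5 (1996), 79–90.
11. S. Letzter, A. Methuku and B. Sudakov, Nearly Hamilton cycles in sublinear expanders, and applications, arXiv:2503.07147.
12. L. Pyber, V. Rödl and E. Szemerédi, Dense graphs without 3-regular subgraphs, *J. Combin. Theory Ser. B* 63 (1995), 41–54.
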